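\documentclass[12pt]{amsart}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation*}{Notation}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cc}{\operatorname{c}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ara}{\operatorname{ara}}
\newcommand{\ord}{\operatorname{ord}}
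\newcommand{\length}{\operatorname{length}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}

\title{Connectedness and arithmetic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over an algebraically closed field of prime characteristic, every connected curve in projective space is a set-theoretic complete intersection. In particular, every connected space curve is the intersection of two surfaces. More generally, a closed subset of $\PP^n$ is cut out by $n-1$ equations if and only if it is connected and has positive dimension. Thus, for homogeneous ideals in prime characteristic, the second vanishing theorem of local cohomology holds with arithmetic rank in place of cohomological dimension.
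\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Arithmetic rank and local cohomology}
Let $\kk$ be a separably closed field, let $I$ be a proper homogeneous ideal of $R=\kk[x_0,\ldots,x_n]$, where $n\geq 2$, and put $X=\Proj(R/I)$. By the second vanishing theorem, the cohomological dimension $\cd(I,R)=\max\{i \mid H^i_I(R)\neq 0\}$ is at most $n-1$ if and only if $X$ is connected and has positive dimension \cite{Har68,Ogu73,PS73,HL90}.

Cohomological dimension is a lower bound for the \emph{arithmetic rank} $\ara(I)$, the smallest number of elements that generate $I$ up to radical. A set defined by $n-1$ equations is therefore connected. This is the first case of the connectedness theorems of Hartshorne and Grothendieck \cite{Har62,Gro68}. N\'u\~nez-Betancourt, Spiroff, and Witt refined the link between local cohomology and connectedness using the Lyubeznik numbers \cite{NBSW19}. We ask whether the implication can be reversed all the way: does connectedness produce the equations? In prime characteristic, it does.

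\begin{theoremx}[Theorem \ref{main: T}] \label{A}
With the notation above, suppose that $\kk$ has prime characteristic. Then
\[
\ara(I)\leq n-1 \ \text{ if and only if } \ X \text{ is connected and } \dim(X)\geq 1.
\]
Equivalently, $\ara(I)\leq n-1$ if and only if $H^n_I(R)=H^{n+1}_I(R)=0$. In this case, the $n-1$ equations can be chosen homogeneous.
\end{theoremx}

The general upper bound known before is $\ara(I)\leq n$ for nonempty $X$, due to Kneser for space curves, and to Eisenbud and Evans in general \cite{Kne60,EE73}. For subsets of \emph{affine} $n$-space without isolated points, Lyubeznik obtained $n-1$ equations in prime characteristic \cite{Lyu88}; connectedness plays no role there.

Theorem \ref{A} implies that $\ara(I)=\cd(I,R)$ whenever $\cd(I,R)\geq n-1$, and this range cannot be enlarged (Corollary \ref{araCd: C} and Example \ref{Veronese: E}). It also shows that the Lyubeznik numbers $\lambda_{0,1}$ and $\lambda_{1,2}$ studied in \cite{NBSW19} determine the arithmetic rank unless both vanish (Corollary \ref{Lyu: C}).

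\subsection*{Set-theoretic complete intersections}
The central case of Theorem \ref{A} is that of curves. A curve in $\PP^n$ is a \emph{set-theoretic complete intersection} if it is the common zero set of $n-1$ forms. Whether every connected curve in $\PP^3$ has this property is a classical problem that grew out of Kronecker's work of 1882. It has been open in every characteristic, even for smooth irreducible curves; see \cite{Lyu89,HP19} for its history.

In prime characteristic, Cowsik and Nori solved the affine version of the problem \cite{CN78}. The projective version was known for special classes of curves, such as monomial curves, by work of Hartshorne and Moh \cite{Har79,Moh85}, and curves with a cuspidal plane projection, by work of Ferrand \cite{Fer79}. We solve it for all curves, with no restriction on singularities or on the number of components.

\begin{theoremx}[Theorem \ref{space: T} and Corollary \ref{curves: C}] \label{B}
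Over a separably closed field of prime characteristic, every connected curve in $\PP^n$ is a set-theoretic complete intersection.
\end{theoremx}

As in \cite{CN78,Fer79,Har79}, we project to the plane, and use Frobenius to descend functions along bijective maps. The difficulty is that a plane projection $f=0$ of a space curve $C$ usually has double points. We deal with them in three steps.

In Section \ref{projection: S}, we move $C$ by purely inseparable self-maps of $\PP^3$ until one component of its projection has a cusp of very high multiplicity, and hence few double points relative to its degree. In Section \ref{ample: S}, we use connectedness to show that the curve then supports an ample divisor on a weighted blowup of the plane at the double points. This produces a surface $aT=b$, where $b$ is a power of $f$; it is a monoid, as in Cayley's classical description of space curves. In Section \ref{space: S}, we map the normalization of the monoid to three-space in a second way, which separates the branches of the curve $T=0$ at its double points. The weights of the blowup are chosen with denominator a power of the characteristic, and this allows a power of $T$ to descend to the new image. Section \ref{rank: S} deduces Theorem \ref{A} by induction on $n$.

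The degrees of our equations depend on the characteristic, and we make no claim in characteristic zero.

\section{Frobenius and models of a curve}

This section introduces operations on a space curve under which defining equations can be transported. They rest on a well-known descent property of Frobenius, whose proof we include.

\begin{notation*}
Until Section \ref{rank: S}, the field $\kk$ is algebraically closed of characteristic $p>0$. The symbols $q$, $q'$, $q_0$, and $q_1$ denote powers of $p$, and points are closed points. A \emph{curve} is a reduced projective $\kk$-scheme of pure dimension one.
\end{notation*}

\begin{lemma} \label{descent: L}
Let $A\subseteq B$ be a finite extension of reduced, finitely generated $\kk$-algebras. If $g\in B$ is constant on the fiber of $\Spec(B)\to\Spec(A)$ over each point, then $g^q\in A$ for some $q$.
\end{lemma}

\begin{proof}
Put $A_q=A[g^q]$. The map $\Spec(A_q)\to\Spec(A)$ is injective on points, so $g^q\otimes 1-1\otimes g^q$ is nilpotent in $A_q\otimes_A A_q$. The finite $A$-modules $A_q/A$ decrease with $q$, so their supports stabilize. Suppose that the stable support is nonempty, and localize at one of its minimal primes. The modules $A_q/A$ then have finite length for large $q$, so the rings $A_q$ stabilize to a ring $A'\neq A$. For large $q$, the element $g^q$ generates $A'$ and satisfies $g^q\otimes 1=1\otimes g^q$ in $A'\otimes_A A'$. Hence $A'\otimes_A A'\cong A'$. It follows that $A'$ has dimension one after tensoring with the residue field of $A$, and Nakayama's lemma gives the contradiction $A'=A$.
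\end{proof}

Let $\cM$ be an ample line bundle on a curve $C$. Sections $s_0,\ldots,s_m$ of $\cM$ with no common zero define a finite morphism $(s_0:\cdots:s_m)$ from $C$ to $\PP^m$. We say that a section $t$ of $\cM$ is \emph{constant on the fibers} of this morphism if $t/s_i$ is constant on each fiber on which $s_i\neq 0$.

It is convenient to regard sections as functions on the normal affine surface
\[
\widehat C=\coprod_i \Spec\Big(\bigoplus_{j\geq 0}H^0(\widetilde C_i,\cM^j)\Big),
\]
where the $\widetilde C_i$ are the normalizations of the components of $C$. The sections $s_0,\ldots,s_m$ define a finite map from $\widehat C$ onto the affine cone over the image of $C$. If $t$ is constant on the fibers, then Lemma \ref{descent: L} gives
\begin{equation} \label{descent: e}
t^q=h(s_0,\ldots,s_m) \quad \text{for some $q$ and some form $h$ of degree $q$.}
\end{equation}

\begin{definition} \label{model: D}
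A \emph{model} of $C$ is a quadruple $(s_0,s_1,s_2,s_3)$ of sections of an ample line bundle that defines an injective morphism $C\to\PP^3$. A model is \emph{derived} from another if it is obtained by a sequence of the following operations, each of which preserves injectivity:
\begin{enumerate}[label=\textup{(\alph*)}]
\item Apply an invertible linear transformation to the four sections.
\item Raise all four sections to the $q$-th power.
\item If $s_0,s_1,s_2$ have no common zero, replace $s_3$ by $s_3+t$, where $t$ is constant on the fibers of $(s_0:s_1:s_2)$.
\end{enumerate}
\end{definition}

\begin{lemma} \label{derived: L}
If the image of a derived model is the zero set of two forms, then so is the image of the original model.
\end{lemma}

\begin{proof}
It suffices to treat one operation. Let $F$ and $G$ define the new image. Case (a) is clear, and in case (b) we substitute $x_i^q$ for $x_i$. In case (c), write $t^q=h(s_0,s_1,s_2)$ as in \eqref{descent: e}. The forms $F^q$ and $G^q$ are polynomials in $x_0,x_1,x_2,x_3^q$, and we substitute $x_3^q+h$ for $x_3^q$ in them. The resulting forms define the preimage of the new curve under the bijection
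\[
(x_0:x_1:x_2:x_3)\mapsto \big(x_0:x_1:x_2:x_3+h(x_0,x_1,x_2)^{1/q}\big)
\]
of the points of $\PP^3$. This preimage is the original curve.
\end{proof}

\section{Plane projections and double points} \label{projection: S}

Our aim in this section is to derive, from any model, one whose plane projection has few double points (see Proposition \ref{good: P}). Let $C_1,\ldots,C_r$ be the components of $C$.

Call a finite morphism $\pi\colon C\to\PP^2$ \emph{simple} if only finitely many of its fibers have more than one point, and each such fiber consists of two nonsingular points of $C$. The images of these fibers are the \emph{double points} of $\pi$, and $\Delta\subseteq\PP^2$ denotes the set of double points.

If $\pi$ is simple, then the reduced plane curves $D_i=\pi(C_i)$ are distinct, and each map $C_i\to D_i$ induces a purely inseparable extension of function fields. The normalizations of $C$ and $\pi(C)$ are therefore in bijection. In particular, $\pi(C)$ has exactly two analytic branches at each $z\in\Delta$, one for each point of $\pi^{-1}(z)$. We write $c_z$ for their intersection multiplicity, and $d_i$ for the degree of $D_i$.

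\begin{definition} \label{good: D}
A model $(s_0,s_1,s_2,s_3)$ is \emph{good} if $s_0,s_1,s_2$ have no common zero, the morphism $\pi=(s_0:s_1:s_2)$ is simple, and
\[
4\kappa<d_1^2,
\]
where $\kappa$ is the sum of the $c_z$ over all $z\in\Delta$ with $\pi^{-1}(z)\subseteq C_1$.
\end{definition}

\begin{example} \label{cubic: E}
Let $p=2$, and let $C=\PP^1$ have coordinates $\sigma,\tau$. The image of the model $(\sigma^3+\tau^3,\sigma^2\tau,\sigma\tau^2,\sigma^3)$ is a twisted cubic. Its projection is the cubic $x_0x_1x_2+x_1^3+x_2^3=0$, with one node, so the model is good. In contrast, a nodal projection of a smooth rational curve of degree $d$ has $\kappa=\binom{d-1}{2}$, and the inequality fails for every $d\geq 6$.
\end{example}

Operation (c) constrains the new section at only finitely many points. We use the remaining freedom to make it vanish to high order at a fixed point $o\in C_1$, chosen to be a nonsingular point of $C$.

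\begin{lemma} \label{exchange: L}
Let $(s_0,s_1,s_2,s_3)$ be a model with line bundle $\cM$. Suppose that $s_0$ and $s_1$ have no common zero, that only finitely many fibers of $\psi=(s_0:s_1:s_2)$ have more than one point, and that $s_3(o)=0$. Given a finite set $\Sigma\subseteq C\setminus\{o\}$, there exist $q$ and a section $t$ of $\cM^q$ with the following properties:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $t-s_3^q$ is constant on the fibers of $(s_0^q:s_1^q:s_2^q)$.
\item $\ord_o(t)\geq \frac34\deg(\cM^q|_{C_1})$.
\item $t$ has no zero in $\Sigma$.
\item $(s_0^q:s_1^q:t)$ is simple, and the image of $o$ is not a double point.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho=(s_0:s_1)$, a finite morphism to $\PP^1$. Let $Z$ be a finite union of fibers of $\rho$ that contains $o$, the set $\Sigma$, the singular points of $C$, and every fiber of $\psi$ with more than one point. Choose a linear combination $s$ of $s_0$ and $s_1$ with no zero in $Z$. The function $s_3/s$ is injective on each fiber of $\psi$ in $Z$, and it vanishes at $o$. By adding a suitable constant on each of these fibers, we obtain an injective function $\chi\colon Z\to\kk$ with $\chi(o)=0$.

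For large $q_0$ and $m=\lceil\frac34\deg(\cM^{q_0}|_{C_1})\rceil$, the line bundle $\mathcal N=\cM^{q_0}(-mo)$ has positive degree on every component, so it is ample. For large $q_1$, the bundle $\mathcal N^{q_1}$ is a tensor product of $|Z|+1$ very ample line bundles, so its sections take arbitrary values at any $|Z|+2$ distinct points. Put $q=q_0q_1$, and let $\mathcal T$ be the set of sections
\[
t\in H^0(C,\mathcal N^{q_1})\subseteq H^0(C,\cM^q) \quad\text{with}\quad t/s^q=\chi^q \text{ on } Z.
\]
Then $\mathcal T$ is a nonempty affine space, and its members take arbitrary values at any three distinct points of $C\setminus Z$.

Every $t\in\mathcal T$ satisfies (1), (2), and (3). Moreover, each fiber of $\pi_t=(s_0^q:s_1^q:t)$ lies in a fiber of $\rho$, so a fiber that meets $Z$ is a single point. Now let $j=2$ or $3$. The $j$-tuples of distinct points of $C\setminus Z$ that lie in one fiber of $\rho$ form a variety of dimension at most one. For each such tuple, the $t\in\mathcal T$ for which $\pi_t$ identifies its $j$ points form an affine subspace of codimension $j-1$. The corresponding incidence variety thus has dimension at most $\dim(\mathcal T)+2-j$. Consequently, for general $t$, the map $\pi_t$ identifies no triple and only finitely many pairs. This proves (4).
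\end{proof}

\begin{proposition} \label{good: P}
From every model of a curve, one can derive a good model.
\end{proposition}

\begin{proof}
After a linear change of coordinates, $s_0$ and $s_3$ have no common zero, $s_0(o)\neq 0$, and $s_1(o)=s_2(o)=0$. The pairs of distinct points identified by $(s_0:s_3)$ form a variety of dimension at most one, and each pair is separated by $s_1$ or by $s_2$. After adding a general multiple of $s_1$ to $s_2$, the morphism $(s_0:s_3:s_2)$ therefore identifies only finitely many pairs.

Apply Lemma \ref{exchange: L} to $(s_0,s_3,s_2,s_1)$, with $\Sigma$ the zero set of $s_0$, and rename the derived model $(s_0^q,t,s_2^q,s_3^q)$ as $(s_0,s_1,s_2,s_3)$. By (3) and (4), the lemma now applies to $(s_0,s_1,s_3,s_2)$, with $\Sigma=\varnothing$. Renaming again, we have a derived model, with line bundle $\cM$, for which $\pi=(s_0:s_1:s_2)$ is simple, $\pi(o)\notin\Delta$, and both $s_1$ and $s_2$ vanish at $o$ to order at least $\frac34\deg(\cM|_{C_1})$.

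Let $\delta$ be the degree of $C_1\to D_1$. Then $\deg(\cM|_{C_1})=\delta d_1$, and the map of normalizations has ramification index at most $\delta$ at $o$. Hence the multiplicity $\mu$ of $D_1$ at $\pi(o)=(1:0:0)$ satisfies $\frac34 d_1\leq\mu\leq d_1$. In the genus formula for $D_1$, the point $\pi(o)$ contributes at least $\binom{\mu}{2}$, and the double points contribute at least $\kappa$. Therefore
\[
2\kappa\leq (d_1-1)(d_1-2)-\mu(\mu-1)\leq d_1^2-\mu^2\leq \tfrac{7}{16}d_1^2,
\]
and $4\kappa<d_1^2$.
\end{proof}

\section{Connectedness and ample line bundles} \label{ample: S}

Given a good model of a connected curve, we now construct a plane curve with prescribed behavior at the double points, and of small enough degree (see Proposition \ref{form: P}).

\begin{setting} \label{good: Setting}
Let $(s_0,s_1,s_2,s_3)$ be a good model of a connected curve $C$, with $\pi$, $\Delta$, $D_i$, $d_i$, and $c_z$ as in Section \ref{projection: S}. Number the components so that each $C_i$ with $i>1$ meets an earlier one. For $z\in\Delta$, write $\pi^{-1}(z)=\{P_z,P'_z\}$, where $P_z\in C_{i(z)}$, $P'_z\in C_{j(z)}$, and $i(z)\leq j(z)$. Let $(\cO_z,\m_z)$ be the local ring of $\PP^2$ at $z$.

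After a linear change of $s_0,s_1,s_2$, we assume that $x_0$ has no zero in $\Delta$. For a form $g$, we put $g_*=g/x_0^{\deg g}$. Since the model is injective, the scalar
\[
\epsilon_z=(s_3/s_0)(P'_z)-(s_3/s_0)(P_z)
\]
is nonzero.
\end{setting}

Let $f_i$ be an equation of $D_i$. Given positive integers $m_1,\ldots,m_r$, put $f=\prod_i f_i^{m_i}$ and $d=\deg(f)$. For $z\in\Delta$, fix a factorization $f_*=u_zv_z$ in $\widehat\cO_z$, where $u_z$ defines the branch of $P_z$ with multiplicity $m_{i(z)}$, and $v_z$ defines the branch of $P'_z$ with multiplicity $m_{j(z)}$. For \emph{weights} $\theta=(\theta_z)\in(0,1)^\Delta$ and an irreducible curve $\Gamma\subseteq\PP^2$, define
\[
S_\theta(\Gamma)=\sum_{z\in\Delta}\ \sum_{\gamma}\min\left\{\frac{\ord_\gamma(u_z)}{\theta_z},\ \frac{\ord_\gamma(v_z)}{1-\theta_z}\right\},
\]
where $\gamma$ runs over the branches of $\Gamma$ at $z$. Each minimum is finite, since $u_z$ and $v_z$ are coprime.

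The next lemma is the only step in the proof for space curves that uses connectedness.

\begin{lemma} \label{components: L}
In Setting \ref{good: Setting}, there exist positive integers $m_i$ and rational weights $\theta$ such that $S_\theta(D_i)<d\,d_i$ for every $i$.
\end{lemma}

\begin{proof}
Take positive rational numbers $\eta_z$, to be chosen independently of the $m_i$, and set
\[
\theta_z=\frac{\eta_z m_{i(z)}}{\eta_z m_{i(z)}+m_{j(z)}}.
\]
The branches of $P_z$ and $P'_z$ then contribute to $S_\theta(D_{i(z)})$ and $S_\theta(D_{j(z)})$ the respective amounts
\begin{equation} \label{contribution: e}
\frac{m_{j(z)}c_z}{1-\theta_z}=c_z\big(\eta_z m_{i(z)}+m_{j(z)}\big), \qquad
\frac{m_{i(z)}c_z}{\theta_z}=c_z\big(m_{i(z)}+\eta_z^{-1}m_{j(z)}\big).
\end{equation}
Thus $d\,d_i-S_\theta(D_i)=\sum_j b_{ij}m_j$, with coefficients $b_{ij}$ that do not depend on $m_1,\ldots,m_r$.

For $i\neq j$, the coefficient $b_{ij}$ is $d_id_j$ minus the sum of the $c_z$ over $z\in\Delta\cap D_i\cap D_j$. By B\'ezout's theorem, $b_{ij}\geq 0$. A point of $C_i\cap C_j$ is singular on $C$, so its image is not in $\Delta$. Hence $b_{ij}\geq 1$ if $C_i$ meets $C_j$. Next, take $\eta_z=1$ whenever $i(z)=j(z)$. Then
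\[
b_{11}=d_1^2-4\kappa-\sum_{i(z)=1<j(z)}c_z\eta_z,
\]
and since the model is good, we can choose the remaining $\eta_z$ so small that $b_{11}>0$.

Finally, let $m_i=M^{r-i}$, where $M$ is an integer larger than every $|b_{ii}|$. Then $\sum_j b_{1j}m_j\geq b_{11}m_1>0$. For $i>1$, the component $C_i$ meets an earlier one, so $\sum_j b_{ij}m_j\geq (M+b_{ii})m_i>0$.
\end{proof}

We fix these $m_i$, and with them $f$, $d$, $u_z$, and $v_z$. Given rational weights $\theta$, choose a positive integer $N$ such that all $N/\theta_z$ and $N/(1-\theta_z)$ are integers, and put
\begin{equation} \label{ideal: e}
U_z=u_z^{N/\theta_z},\qquad V_z=v_z^{N/(1-\theta_z)},\qquad J_z=(U_z,V_z)\subseteq\widehat\cO_z.
\end{equation}
The elements $U_z,V_z$ form a regular sequence. Hence $J_z^l$ has colength $\binom{l+1}{2}\length(\widehat\cO_z/J_z)$, and the fiber cone $\bigoplus_l J_z^l/\m_zJ_z^l$ is the polynomial ring $\kk[U_z,V_z]$.

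A small change of weights extends the inequality of Lemma \ref{components: L} to all plane curves.

\begin{lemma} \label{allCurves: L}
There exist weights $\theta$, with every $\theta_z\in\ZZ[1/p]$, such that $S_\theta(\Gamma)<d\deg(\Gamma)$ for every irreducible curve $\Gamma\subseteq\PP^2$.
\end{lemma}

\begin{proof}
Let $\theta^0$ be the weights from Lemma \ref{components: L}, and form the ideals \eqref{ideal: e} for $\theta^0$. By \eqref{contribution: e},
\[
\frac{1}{N^2}\sum_z\length(\widehat\cO_z/J_z)=\sum_z\frac{m_{i(z)}m_{j(z)}c_z}{\theta^0_z(1-\theta^0_z)}=\sum_i m_iS_{\theta^0}(D_i)<d^2.
\]
Choose a rational number $0<d'<d$ whose square still exceeds the left side. Counting dimensions, we find an integer $l>0$ and a nonzero form $g$ of degree $lNd'$ such that $g_*\in J_z^l$ for all $z\in\Delta$.

If $\Gamma$ is not a component of $\V(g)$, then B\'ezout's theorem gives $S_{\theta^0}(\Gamma)\leq d'\deg(\Gamma)$. The desired inequality therefore holds for all such $\Gamma$ as soon as the ratios $\theta^0_z/\theta_z$ and $(1-\theta^0_z)/(1-\theta_z)$ are all less than $d/d'$. This condition defines an open neighborhood of $\theta^0$. After shrinking the neighborhood, the inequality holds on it for the $D_i$ as well.

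It remains to treat the finitely many components $\Gamma$ of $\V(g)$ other than the $D_i$. If $\Gamma$ misses $\Delta$, then $S_\theta(\Gamma)=0$. Otherwise, B\'ezout's theorem for $\Gamma$ and $f$ gives
\[
\sum_z\sum_\gamma\big(\ord_\gamma(u_z)+\ord_\gamma(v_z)\big)\leq d\deg(\Gamma).
\]
For positive numbers $\alpha$ and $\beta$, we have $\min\{\alpha/\theta_z,\beta/(1-\theta_z)\}<\alpha+\beta$ unless $\theta_z=\alpha/(\alpha+\beta)$. So it suffices that each $\theta_z$ avoid finitely many values. Since $\ZZ[1/p]$ is dense in $\mathbb R$, all of these requirements can be met.
\end{proof}

From now on, $\theta$ is as in Lemma \ref{allCurves: L}, and $N$, $U_z$, $V_z$, and $J_z$ refer to these weights.

\begin{proposition} \label{form: P}
There exist a positive integer $l$ with every $l\theta_z\in\ZZ$, a power $e$ of $p$, and a form $a$ of positive degree, such that, with $b=f^{lN}$,
\begin{enumerate}[label=\textup{(\arabic*)}]
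\item $a$ and $b$ are coprime, and $\deg(b)-\deg(a)=e$;
\item for every $z\in\Delta$, we have
\[
b_*=U_z^{l\theta_z}V_z^{l(1-\theta_z)} \quad\text{and}\quad \epsilon_z^e\,a_*\equiv U_z^l-V_z^l \pmod{\m_zJ_z^l}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Whenever all $l\theta_z$ are integers, the formula for $b_*$ follows from $f_*=u_zv_z$ and \eqref{ideal: e}.

Let $\cJ$ be the ideal sheaf on $\PP^2$ that is trivial outside $\Delta$ and has completed stalks $J_z$. Let $\beta\colon\widetilde\PP\to\PP^2$ be its blowup, an integral projective surface, and put
\[
\cL=\cJ\cO_{\widetilde\PP}\otimes\beta^*\cO(Nd).
\]
The fiber over $z\in\Delta$ is $E_z=\Proj\kk[U_z,V_z]$, on which $\cL$ has degree one. Every other irreducible curve in $\widetilde\PP$ is the strict transform of a plane curve $\Gamma$. Computing on the normalization of $\Gamma$, we see that $\cL$ has degree $N(d\deg(\Gamma)-S_\theta(\Gamma))>0$ on it. A power of $f$ is a nonzero section of a positive power of $\cL$, and its zero divisor is nonempty, so $\cL$ has positive self-intersection. By the Nakai--Moishezon criterion \cite[Theorem I.5.1]{Har70}, $\cL$ is ample.

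Choose $l_0>0$ such that all $l_0\theta_z$ are integers and $\mathcal A=\cL^{l_0}\otimes\beta^*\cO(-1)$ is ample. Let $e$ be a large power of $p$, and put $l=l_0e$. Then $\beta_*(\cJ^l\cO_{\widetilde\PP})=\cJ^l$, so the sections of $\mathcal A^e$ are the forms $a$ of degree $lNd-e$ with $a_*\in J_z^l$ for all $z$. This degree is positive because $\mathcal A$ is ample. The restriction of $a$ to $E_z$ is the class of $a_*$ in $J_z^l/\m_zJ_z^l$. Fix one point of $\widetilde\PP$ over each $D_i\setminus\Delta$. By Serre vanishing, for large $e$, some section of $\mathcal A^e$ restricts to $\epsilon_z^{-e}(U_z^l-V_z^l)$ on each $E_z$ and is nonzero at each of these points. The corresponding form $a$ satisfies (1) and (2).
\end{proof}

\section{Connectedness and equations of space curves} \label{space: S}

We now turn the forms of Proposition \ref{form: P} into two equations for the curve. We remain in Setting \ref{good: Setting}, and fix $q$ such that every $\alpha_z=q\theta_z$ is an integer.

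Let $T=b/a$, a homogeneous rational function of degree $e$. Let $B$ be the integral closure of $\kk[x_0,x_1,x_2,T]$ in $\kk(x_0,x_1,x_2)$. It is a finitely generated, positively graded normal domain of dimension three. Put $Y=\Spec(B)$, and let $\xi=(x_0,x_1,x_2)\colon Y\to\A^3$. The map $(\xi,T)\colon Y\to\A^4$ is finite.

Let $\Lambda\subseteq Y$ be the zero set of $a$, with its reduced structure. Since $B[1/a]=\kk[x_0,x_1,x_2][1/a]$, the map $\xi$ identifies $Y\setminus\Lambda$ with $\A^3\setminus\V(a)$. Since $b=aT$, it sends $\Lambda$ into $\V(a,b)$, a finite union of lines through the origin. These lines are indexed by the common zeros $z$ of $a$ and $b$ in $\PP^2$, which include all points of $\Delta$. Let $\Lambda_z$ be the preimage in $Y$ of the line indexed by $z$. The sets $\Lambda_z$ cover $\Lambda$, and any two of them meet exactly in $\Lambda_0=\xi^{-1}(0)$.

\begin{lemma} \label{local: L}
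For $z\in\Delta$, choose $g_z\in\cO_z$ with $g_z\equiv U_z^l \pmod{\m_zJ_z^l}$, and put $w_z=x_0^e\,g_z/a_*$. The rational function $w_z$ on $Y$ is regular at each point of $\Lambda_z\setminus\Lambda_0$, and its value there satisfies
\begin{equation} \label{relation: e}
T^q=w_z^{\alpha_z}\big(w_z-(\epsilon_zx_0)^e\big)^{q-\alpha_z}.
\end{equation}
\end{lemma}

\begin{proof}
Put $K=J_z^l\cap\cO_z$, so that $K\widehat\cO_z=J_z^l$. By Proposition \ref{form: P}(2), the classes of $a_*$ and $b_*$ in the fiber cone $\kk[U_z,V_z]$ are coprime forms of degree $l$. They generate all forms of large degree, so Nakayama's lemma gives $K^{m+1}=(a_*,b_*)K^m$ for large $m$.

Let $y\in\Lambda_z\setminus\Lambda_0$. The ring $\cO_{Y,y}$ is a normal local domain that dominates $\cO_z$, and $b_*=a_*T/x_0^e$ lies in $a_*\cO_{Y,y}$. Hence $K\cO_{Y,y}$ is integral over $a_*\cO_{Y,y}$, and the two ideals are equal by normality. As $g_z\in K$, the function $w_z$ is regular at $y$.

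Proposition \ref{form: P}(2) also gives $g_z-\epsilon_z^ea_*\equiv V_z^l\pmod{\m_zJ_z^l}$, and therefore
\[
b_*^q\equiv g_z^{\alpha_z}(g_z-\epsilon_z^ea_*)^{q-\alpha_z}\pmod{\m_zK^q}.
\]
Multiply by $(x_0^e/a_*)^q$. The error term then lies in $\m_z\cO_{Y,y}$, so it vanishes at $y$, and we obtain \eqref{relation: e}.
\end{proof}

Define a function $\omega$ on the points of $\Lambda$ by
\[
\omega=\begin{cases} w_z & \text{on } \Lambda_z\setminus\Lambda_0, \text{ for } z\in\Delta,\\ T & \text{at all other points.}\end{cases}
\]
The two definitions fit together because the degree $q$ of \eqref{relation: e} is a power of $p$.

\begin{lemma} \label{W: L}
There exist $q'$ and a homogeneous element $W\in B$ of degree $Q=eq'$ such that $W=\omega^{q'}$ on $\Lambda$.
\end{lemma}

\begin{proof}
We claim that $\omega$ pulls back to a regular function on the normalization $\widetilde Z$ of each irreducible component $Z$ of $\Lambda$. If $Z\subseteq\Lambda_0$, or if $Z\subseteq\Lambda_z$ with $z\notin\Delta$, then $\omega=T$ on $Z$. Otherwise, $Z\subseteq\Lambda_z$ for some $z\in\Delta$, and $Z\setminus\Lambda_0$ is dense in $Z$. By Lemma \ref{local: L}, $w_z$ restricts to a rational function on $\widetilde Z$ that satisfies the monic equation \eqref{relation: e}, so it is regular on $\widetilde Z$. At a point lying over $\Lambda_0$, the equation reads $T^q=w_z^q$, so the value of $w_z$ there is $T=\omega$. This proves the claim.

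By Lemma \ref{descent: L}, applied to the normalization of $\Lambda$, some power $\omega^{q'}$ lies in the graded ring $B/\sqrt{aB}$. It has weight $eq'$ for the action of $\kk^*$, so it lifts to a homogeneous element of $B$ of that degree.
\end{proof}

We are free to replace $W$, $q'$, and $Q$ by $W^p$, $pq'$, and $pQ$. The next lemma shows that on the surface $T=0$, the function $W$ recovers the fourth coordinate of our model.

\begin{lemma} \label{lift: L}
The map $(s_0,s_1,s_2)\colon\widehat C\to\A^3$ lifts to a morphism $\iota\colon\widehat C\to Y$ whose image is $\V(T)$. After replacing $W$ as above finitely many times, we have
\[
W\circ\iota=s_3^Q+h(s_0,s_1,s_2)
\]
for some form $h$ of degree $Q$.
\end{lemma}

\begin{proof}
Since $a$ is coprime to $f$, the lift exists on the dense open subset of $\widehat C$ where $a\neq 0$, and $T$ pulls back to zero. As $B$ is integral over $\kk[x_0,x_1,x_2,T]$ and $\widehat C$ is normal, the lift extends to a morphism $\iota$, which is finite and respects the gradings. Its image is a closed subset of $\V(T)$ that contains $\V(T)\setminus\Lambda$. Now $\V(T)$ has pure dimension two, whereas $\V(T)\cap\Lambda$ is finite over $\V(a,b)$, which has dimension one. So the image is all of $\V(T)$.

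By Lemma \ref{descent: L}, it remains to show that $W\circ\iota-s_3^Q$ is constant on the fiber of $\widehat C$ over each point $x\in\V(f)\subseteq\A^3$. Both terms vanish over the origin, so suppose that $x$ represents a point $z\in\pi(C)$.

First let $z\notin\Delta$. Then $\pi^{-1}(z)$ is one point, so $s_3$ is constant on the fiber. The same is true of $W\circ\iota$: if $a(x)\neq 0$, then $\xi^{-1}(x)$ is one point, and if $a(x)=0$, then $W\circ\iota=(T\circ\iota)^{q'}=0$ on the fiber.

Now let $z\in\Delta$. The fiber consists of one point over $P_z$ and one over $P'_z$. Near them, $w_z\circ\iota=s_0^e\,\pi^*(g_z/a_*)$. Recall that
\[
g_z\equiv U_z^l \quad\text{and}\quad \epsilon_z^ea_*\equiv U_z^l-V_z^l \pmod{\m_zJ_z^l}.
\]
In $\widehat\cO_{C,P_z}$, we have $U_z=0$ and $V_z\neq 0$, so $\pi^*(g_z/a_*)$ has the value $0$ at $P_z$. In $\widehat\cO_{C,P'_z}$, we have $V_z=0$ and $U_z\neq 0$, so it has the value $\epsilon_z^e$ at $P'_z$. Thus the value of $W\circ\iota$ at the second point, minus its value at the first, is $(\epsilon_zx_0)^Q$. By the definition of $\epsilon_z$, and because $Q$ is a power of $p$, the same holds for $s_3^Q$.
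\end{proof}

\begin{theorem} \label{space: T}
Over an algebraically closed field of prime characteristic, every connected curve in $\PP^3$ is the zero set of two forms.
\end{theorem}

\begin{proof}
By Lemma \ref{derived: L} and Proposition \ref{good: P}, it suffices to treat the image of a good model. Take $W$ and $h$ as in Lemma \ref{lift: L}, and consider
\[
\nu=(x_0,x_1,x_2,W)\colon Y\to\A^4,
\]
where the coordinates of the target have weights $1,1,1,Q$. Since $W=T^{q'}$ on $\Lambda_0$, the fiber $\nu^{-1}(0)$ is the zero set of $x_0,x_1,x_2,T$, which is the vertex of $Y$. Hence $\nu$ is finite, and its image is a hypersurface $\V(F)$, with $F$ weighted homogeneous.

We claim that $T$ is constant on the fibers of $\nu$. A fiber that meets $Y\setminus\Lambda$ is a single point. On a fiber contained in $\Lambda$, the functions $x_0,x_1,x_2$, and $\omega$ are constant. Such a fiber either lies in $\Lambda_z\setminus\Lambda_0$ for some $z\in\Delta$, where $T$ is determined by \eqref{relation: e}, or lies in the set where $T=\omega$ by definition. This proves the claim.

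By Lemma \ref{descent: L}, a power of $T$ equals $G(x_0,x_1,x_2,W)$ for some weighted homogeneous polynomial $G$. Therefore
\[
\V(F,G)=\nu(\V(T))=\nu(\iota(\widehat C)).
\]
By Lemma \ref{lift: L}, this set is the image of the affine cone over our space curve under the bijective map
\[
(x_0,x_1,x_2,x_3)\mapsto\big(x_0,x_1,x_2,\,x_3^Q+h(x_0,x_1,x_2)\big).
\]
The curve is thus the zero set of $F(x_0,x_1,x_2,x_3^Q+h)$ and $G(x_0,x_1,x_2,x_3^Q+h)$, and both are homogeneous in the standard grading.
\end{proof}

For the twisted cubic, the construction can be carried out by hand.

\begin{example}
In Example \ref{cubic: E}, put $f=x_0x_1x_2+x_1^3+x_2^3$ and $y=x_1+x_2$. One can take $\theta=1/2$, $N=1$, $l=e=2$, $a=y^4$, and $b=f^2$. Then $T=T_0^2$ and $W=W_0^2$, where
\[
T_0=\frac{f}{y^2},\qquad W_0=\frac{(x_0+y)x_1^2}{y^2}+y,\qquad T_0^2=W_0^2+(x_0+y)(W_0+y).
\]
Over the node $(1:0:0)$, the last identity becomes $T_0^2=W_0(W_0+x_0)$. Over $(0:1:1)$, the other common zero of $a$ and $b$, it becomes $T_0=W_0$. On the curve, $W_0=x_2+x_3$, and we arrive at the equations
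\[
y^2(x_1+x_3)+(x_0+y)x_1^2=0,\qquad (x_2+x_3)^2+(x_0+y)(x_1+x_3)=0.
\]
\end{example}

\section{Arithmetic rank of projective varieties} \label{rank: S}

In this section we pass from space curves to arbitrary closed subsets of projective space, and then compare arithmetic rank with cohomological dimension and the Lyubeznik numbers.

\begin{setting} \label{proj: Setting}
Let $\kk$ be a separably closed field of characteristic $p>0$. Let $I$ be a proper homogeneous ideal of $R=\kk[x_0,\ldots,x_n]$, where $n\geq 2$, and put $X=\Proj(R/I)$. Let $A$ be the completion of $R/I$ at its homogeneous maximal ideal.
\end{setting}

The following lemma provides the inductive step. Its proof adapts a familiar device from the affine theory (cf.\ \cite{MK78}): one alters generators of an ideal by high powers of its elements, and removes the extra components with one more equation.

\begin{lemma} \label{patch: L}
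Let $X\subseteq\PP^n$ be a closed subset, and let $H=\V(h)$ be a hypersurface. Suppose that $f_1,\ldots,f_m$ and $g_1,\ldots,g_m$ are forms vanishing on $X$, such that
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\V(f_1,\ldots,f_m)\cap H=X\cap H$, and
\item $\V(g_1,\ldots,g_m)$ agrees with $X$ in an open neighborhood of $X\setminus H$.
\end{enumerate}
Then $X$ is the zero set of $m+1$ forms.
\end{lemma}

\begin{proof}
After taking powers, we may assume that $h$, the $f_i$, and the $g_i$ all have the same degree. Let $\Omega\subseteq\PP^n\setminus H$ be a neighborhood as in (2). On $\Omega$, let $\mathcal I$ be the ideal sheaf of $X$, and let $\mathcal G$ be the ideal sheaf generated by the $g_i/h$. Choose $N\geq 2$ with $\mathcal I^{N-1}\subseteq\mathcal G$, and put
\[
F_i=f_i^N+h^{N-1}g_i,\qquad Z=\V(F_1,\ldots,F_m).
\]
Then $X\subseteq Z$, and $Z\cap H=X\cap H$ by (1). Since $F_i/h^N\equiv g_i/h$ modulo $\mathcal I\mathcal G$, Nakayama's lemma shows that the $F_i/h^N$ generate $\mathcal G$ near $X\setminus H$. Hence $X\setminus H$ is both open and closed in $Z\setminus H$. As $\PP^n\setminus H$ is affine, it has a regular function $G/h^j$ that equals $0$ on $X\setminus H$ and $1$ on $Z\setminus X$. Then $X=\V(F_1,\ldots,F_m,hG)$.
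\end{proof}

\begin{theorem} \label{main: T}
In Setting \ref{proj: Setting}, the following conditions are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X$ is connected and $\dim(X)\geq 1$.
\item $I$ is generated up to radical by $n-1$ forms.
\item $\ara(I)\leq n-1$.
\item $H^n_I(R)=H^{n+1}_I(R)=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (3), and (3) implies (4) by the \v Cech complex. That (4) implies (1) is part of the second vanishing theorem \cite[Theorem 2.9]{HL90}.

Assume (1). We may take $\kk$ algebraically closed. Indeed, $\overline\kk/\kk$ is purely inseparable, so $X$ stays connected over $\overline\kk$, and a suitable $q$-th power of any form over $\overline\kk$ has coefficients in $\kk$. We regard $X$ as a set and use induction on $n$. The cases $X=\PP^n$ and $n=2$ are clear, since $X$ has no isolated points.

Any two points of an irreducible projective variety of positive dimension lie on an irreducible curve in it \cite[\S 6]{Mum70}. As $X$ is connected, every closed subset of $X$ of dimension at most one therefore lies in a connected curve $C\subseteq X$. We always choose $C$ so that it contains all one-dimensional components of $X$, and meets all the others.

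Let $n=3$. Take such a curve $C$, and write $C=\V(F,G)$ by Theorem \ref{space: T}. Let $g$ define the union of the two-dimensional components of $X$, with $g=1$ if there are none. Then $X=\V(gF,gG)$.

Now let $n\geq 4$. By prime avoidance, we can successively choose forms $g_1,\ldots,g_{n-2}$ in $I$ so that each component of $\V(g_1,\ldots,g_i)$ not contained in $X$ has dimension at most $n-i$. Let $X'$ be the closure of $\V(g_1,\ldots,g_{n-2})\setminus X$. Then $\dim(X')\leq 2$ and $\dim(X\cap X')\leq 1$. Take a curve $C$ as above that contains $X\cap X'$.

The lines joining two points of $C$ sweep out a set of dimension at most three. After a change of coordinates, the projection $(x_0:\cdots:x_{n-1})$ is thus defined and injective on $C$. By \eqref{descent: e}, the curve $C$ lies on a hypersurface
\[
H=\V\big(x_n^q-h(x_0,\ldots,x_{n-1})\big).
\]
The projection $H\to\PP^{n-1}$ is finite and bijective, so it is a homeomorphism.

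If $Z$ is a component of $X$ of dimension at least two, then $Z\cap H$ is connected. This is clear if $Z\subseteq H$, and otherwise follows from \cite[Corollary III.7.9]{Har77}, applied to the normalization of $Z$. Since $Z\cap H$ meets $C$, we conclude that $X\cap H$ is connected and has positive dimension. By induction, its image in $\PP^{n-1}$ is the zero set of $n-2$ forms. These forms cut out $X\cap H$ on $H$. By the Nullstellensatz, suitable powers of them agree on $H$ with forms $f_1,\ldots,f_{n-2}$ that vanish on $X$.

The $f_i$ satisfy condition (1) of Lemma \ref{patch: L}. The $g_i$ satisfy condition (2) on $\PP^n\setminus X'$, because $X\cap X'\subseteq H$. The lemma now gives $n-1$ forms with zero set $X$.
\end{proof}

For curves, we obtain a converse to Hartshorne's connectedness theorem. Recall that the Lyubeznik number $\lambda_{i,j}(A)$ is the $i$-th Bass number of $H^{n+1-j}_I(R)$ at the homogeneous maximal ideal \cite{Lyu93}. If $X$ is equidimensional of positive dimension, then $\lambda_{0,1}(A)=0$ exactly when $X$ is connected; see \cite{NBSW19}.

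\begin{corollary} \label{curves: C}
In Setting \ref{proj: Setting}, suppose that $X$ has pure dimension one. The following conditions are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $X$ is connected; that is, $\lambda_{0,1}(A)=0$.
\item $X$ is a set-theoretic complete intersection.
\item $R/J$ is Cohen--Macaulay for some homogeneous ideal $J$ with $\sqrt J=\sqrt I$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main: T} shows that (1) implies (2). Complete intersections are Cohen--Macaulay, so (2) implies (3). Finally, (3) implies (1) by \cite[Proposition 2.1]{Har62}.
\end{proof}

\begin{corollary} \label{araCd: C}
In Setting \ref{proj: Setting}, if $\cd(I,R)\geq n-1$, then $\ara(I)=\cd(I,R)$. This equality holds for every $I$ with $\dim(R/I)\leq 2$, and for every $I$ when $n\leq 3$.
\end{corollary}

\begin{proof}
If $X$ is empty, then both numbers equal $n+1$. Otherwise, $\cd(I,R)\leq\ara(I)\leq n$ by \cite{EE73}, where we pass from $\overline\kk$ to $\kk$ as in the proof of Theorem \ref{main: T}. This settles the case $\cd(I,R)=n$, and Theorem \ref{main: T} settles the case $\cd(I,R)=n-1$.

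The number $\cd(I,R)$ is at least the height of each minimal prime of $I$. It is thus at least $n-1$ when $\dim(R/I)\leq 2$. For $n\leq 3$, only the case $\cd(I,R)\leq 1$ remains, and then $\sqrt I$ is principal, so the equality is clear.
\end{proof}

\begin{example} \label{Veronese: E}
The bound $n-1$ in Corollary \ref{araCd: C} cannot be lowered. Let $p\neq 2$, and let $I$ define the Veronese surface in $\PP^5$. Since $R/I$ is Cohen--Macaulay, $\cd(I,R)=3=n-2$ \cite{PS73}. However, $\ara(I)=4$ \cite{Bar95}.
\end{example}

Finally, let $\cc(A)$ denote the connectedness dimension of $A$, the least dimension of a closed set whose removal disconnects $\Spec(A)$. Grothendieck's connectedness theorem gives $\ara(I)\geq n-\cc(A)$ \cite[Expos\'e XIII]{Gro68}. This bound is attained throughout the range in which \cite{NBSW19} computes $\cc(A)$ from $\lambda_{0,1}(A)$ and $\lambda_{1,2}(A)$.

\begin{corollary} \label{Lyu: C}
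In Setting \ref{proj: Setting}, suppose that $A$ is equidimensional of dimension at least three.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $\ara(I)=n$ if and only if $\lambda_{0,1}(A)\neq 0$.
\item If $\lambda_{0,1}(A)=0$, and $\lambda_{0,2}(A)$ or $\lambda_{1,2}(A)$ is nonzero, then $\ara(I)=n-1$.
\end{enumerate}
In particular, $\ara(I)=n-\cc(A)$ whenever $\cc(A)\leq 1$.
\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{main: T} and the bound $\ara(I)\leq n$. In (2), the theorem gives $\ara(I)\leq n-1$, and the reverse inequality holds because $H^{n-1}_I(R)\neq 0$. If $\cc(A)=0$, then $X$ is disconnected and (1) applies. If $\cc(A)=1$, then $\lambda_{0,1}(A)=0$ and $\lambda_{1,2}(A)\neq 0$ by \cite[Theorem 6.1]{NBSW19}, so (2) applies.
\end{proof}

\begin{remark}
Our proof uses the grading, through the ampleness criterion in Proposition \ref{form: P}. We do not know whether the analogue of Theorem \ref{main: T} holds for arbitrary ideals of a power series ring over $\kk$.
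\end{remark}

\end{document}
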